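\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Trans}{\mathrm{Trans}}
\newcommand{\good}{\mathrm{good}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tl}[1]{\widetilde{#1}}
\newcommand{\pair}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title[Local intertwining relations beyond $A$-packets]
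{Local Intertwining Relations beyond $A$-packets\\ and for Metaplectic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the normalized self-intertwining operators of classical and $p$-adic metaplectic groups on every composition factor of an induced representation, in terms of the enhanced $L$-parameter of that factor. The classical component of the inducing representation is any irreducible representation at which the operators are defined. The general linear components are self-dual, with irreducible product and irreducible squares, and the condition on squares cannot be dropped. From this and the tempered theory we deduce, by local arguments, the local intertwining relation for all $A$-parameters of quasi-split classical groups and of metaplectic groups over $p$-adic fields. This extends the theorem of Atobe, Gan, Ichino, Kaletha, M\'inguez and Shin on co-tempered parameters, and settles the $p$-adic case of a problem of W.-W. Li.
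\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A self-intertwining operator of an induced representation becomes canonical once it is normalized by local factors, and one can ask for its eigenvalues. When the inducing representation lies in an $A$-packet, Arthur's local intertwining relation answers this question in terms of endoscopy. We give an answer which makes no reference to $A$-packets, and then use it to prove Arthur's relation in new cases.

\subsection{Context}
For quasi-split classical groups, the local intertwining relation is part of the endoscopic classification of Arthur \cite{Ar} and Mok \cite{Mok}. Atobe, Gan, Ichino, Kaletha, M\'inguez and Shin \cite[Theorem 1.10.5]{AGIKMS} proved it locally for co-tempered parameters, assuming it for tempered parameters and for all $A$-parameters of smaller groups. The other $A$-parameters are reached from these by globalization. The twisted weighted fundamental lemma, on which the classification depended, has now been proven by Halleck-Dub\'e \cite{HD}. Inner forms of $\GL_N$ are treated in \cite{AKMS}. Thus, for quasi-split classical groups, the eigenvalues are known when the inducing representation is of Arthur type.

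For $p$-adic metaplectic groups, the tempered theory is due to Gan--Savin \cite{GS}, Luo \cite{Luo} and Ishimoto \cite{Is1,Is2}. Li \cite{Li} constructed the $A$-packets by a global method which avoids the local intertwining relation, and J. Chen \cite{CJ} described them explicitly. Establishing the relation for non-tempered parameters is one of the problems listed in \cite[Introduction]{Li}.

\subsection{Results, proofs and organization}
Let $G$ be a quasi-split symplectic, orthogonal or unitary group over a local field of characteristic zero, or a $p$-adic metaplectic group. Here we describe the results for a $p$-adic field and a maximal Levi subgroup $\GL_k\times G_0$. An irreducible representation $\pi$ has an $L$-parameter $\phi_\pi$ and a character $\eta_\pi$ of the component group. We write $n(\phi,\phi')$ for the order of the pole of $L(s,\phi\otimes\phi'^\vee)$ at $s=1$.

\subsubsection{Main Theorem 1}
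Let $\tau$ be a self-dual representation of $\GL_k$ with $\tau\times\tau$ irreducible, and let $\pi_0$ be any irreducible representation of $G_0$. Theorem \ref{main1} says that the normalized operator on $\tau\rtimes\pi_0$, whenever it is defined, is an involution which acts on each composition factor $\pi$ by
\[
(-1)^{n(\phi_\tau,\phi_{\pi_0})-n(\phi_\tau,\phi_\pi)}\,\eta_\pi(\phi_\tau).
\]
The operator is defined if $\tau\rtimes\pi_0$ is semisimple or multiplicity-free. So the theorem covers all unitary $\tau\boxtimes\pi_0$ with $\tau$ self-dual, as well as non-unitary data. The formula can fail when $\tau\times\tau$ is reducible (Section \ref{example}).

The main diagram of \cite[Theorem 6.5.1]{AGIKMS} gives the eigenvalue on the most non-tempered constituents. In the co-tempered case there is at most one other constituent, and it is reached by Aubert duality. In general there are many. We reach all of them by inducing a second time: the eigenvalue on $\pi$ turns out to be the eigenvalue of the operator on the whole of $\tau\rtimes\pi$, and the main diagram applies there. This step adapts an argument of Kang--Kashiwara--Kim--Oh \cite{KKKO}, which Lapid--M\'inguez \cite{LM} brought to $p$-adic general linear groups.

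\subsubsection{Main Theorem 2}
Theorem \ref{main2} gives the local intertwining relation for every $A$-parameter over a $p$-adic field, starting from tempered parameters alone. The relation itself is new for metaplectic groups. For the other groups, what is new is that it follows from the tempered case by local arguments.

By Theorem \ref{main1}, the task is to identify the endoscopic character of a member of an $A$-packet with the sign above. We follow M{\oe}glin's strategy \cite{Moe,X2,At1} of moving the summands of the parameter apart and returning by Jacquet functors. When the summands are far apart, a count of highest weight vectors shows that the relevant operators are scalars. We then show that this property, and the value of the scalar, survive the return. The argument reconstructs the packets on the way. Their existence and multiplicity one are known \cite{Ar,Mok,Moe,Li,CJ}, and we claim no novelty for them.

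\subsubsection{Scope and organization}
We use the tempered theory in all ranks. Our argument therefore does not replace \cite{AGIKMS} inside Arthur's induction. We do not reprove unitarity, and we do not treat archimedean metaplectic groups.

Section \ref{sec.setup} lists the inputs and states the theorems. Theorem \ref{main1} is proven in Section \ref{sec.eigen}, and Theorem \ref{main2} in Sections \ref{sec.sep} and \ref{sec.general}.

\section{The tempered theory and the main theorems}\label{sec.setup}
Our conventions for pinnings, measures and transfer factors are those of \cite[Section 1]{AGIKMS}, and of \cite{Is1,Li} for metaplectic groups.

\subsection{Groups and representations}
Let $F$ be a local field of characteristic zero with a non-trivial additive character $\psi_F$. The group $G$ runs through one of the towers of quasi-split groups
\[
\SO_{2n+1}(F),\quad \Sp_{2n}(F),\quad \mathrm{O}_{2n}(F),\quad \mathrm{U}_n,\quad \Mp_{2n}(F),
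\]
in which the discriminant of $\mathrm{O}_{2n}$ and the parity of $n$ for $\mathrm{U}_n$ are fixed. We call the first four \emph{linear}. In the last case $F$ is non-archimedean and representations are genuine. Let $E$ be the quadratic extension defining $\mathrm{U}_n$, and $E=F$ otherwise.

Let $\theta$ be the pinned involution of $\GL_k(E)$ giving the conjugate-dual $\tau^\theta$. We write \emph{self-dual} for conjugate-self-dual, and put $\tau_s=\tau|\cdot|_E^s$. Normalized induction is denoted by $\times$ and $\rtimes$. Unitary induction is irreducible for general linear groups \cite{Be,Ba}.

An irreducible representation $\pi$ has a standard module $\II_\pi$. Let $\|\pi\|$ be the Euclidean norm of its exponent. By \cite[IV.4.13, XI.2.13]{BW} (see \cite{BJ} for covers):
\begin{itemize}
\item[(L)] $\pi$ occurs once in $\II_\pi$, and all other constituents $\pi'$ satisfy $\|\pi'\|<\|\pi\|$.
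\end{itemize}

\subsection{$L$-parameters}
We view the $L$-parameter $\phi_\pi$ of a representation $\pi$ of $G$ as a self-dual representation of $L_E$. An irreducible summand has \emph{good parity} if it is self-dual with the sign prescribed by the tower. To each such summand $\mu$, the representation $\pi$ attaches a sign $\eta_\pi(\mu)$. For a representation $\phi'$ of $L_E$, let $\eta_\pi(\phi')$ be the product of the $\eta_\pi(\mu)$ over the $\mu$ of good parity having odd multiplicity in $\phi'$. It is \emph{defined} if all these $\mu$ occur in $\phi_\pi$. For non-archimedean $F$, the map $\pi\mapsto(\phi_\pi,\eta_\pi)$ is a bijection onto the pairs $(\phi,\eta)$, subject to $\eta(\phi)=1$ when $G$ is linear.

Put $\gamma_A(s,\phi)=\ep(s,\phi)L(1+s,\phi)/L(s,\phi)$. Suppose that $F$ is non-archimedean. The number $n(\phi,\phi')$ of the introduction counts the pairs formed by a segment of $\phi$ and a segment of $\phi'$ such that the first precedes the second in the sense of \cite{Z}. If $\phi,\phi_1,\phi_2$ are self-dual and $\phi_1,\phi_2$ have the same infinitesimal parameter, the proof of \cite[Lemma 1.7.3]{AGIKMS} gives
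\begin{equation}\label{gamma}
\left.\frac{\gamma_A(s,\phi\otimes\phi_1^\vee)}{\gamma_A(s,\phi\otimes\phi_2^\vee)}\right|_{s=0}=(-1)^{n(\phi,\phi_1)-n(\phi,\phi_2)}.
\end{equation}

\subsection{Normalized intertwining operators}\label{sec.NIO}
Let $P=MN$ be a standard parabolic subgroup with $M=\GL_{k_1}(E)\times\dots\times\GL_{k_t}(E)\times G_0$. Let $\pi_M=\tau_1\boxtimes\dots\boxtimes\tau_t\boxtimes\pi_0$ be irreducible, and let $\phi$ be the $L$-parameter for $G$ given by that of $\pi_M$. Put
\[
\LL(\pi_M)=\{\Pi\mid \phi_\Pi=\phi,\ \eta_\Pi\text{ extends }\eta_{\pi_0}\}.
\]

Suppose that the $\tau_i$ are self-dual. Let $w$ be a signed permutation of the general linear factors with $w\pi_M\cong\pi_M$. Let $I_w$ be the set of indices whose sign is changed, and put $\phi_w=\bigoplus_{i\in I_w}\phi_{\tau_i}$. The Tits lifting $\tl w$ preserves the pinning of $M$ and centralizes $G_0$. We normalize $w\pi_M\cong\pi_M$ by Whittaker functionals on the standard modules of the $\tau_i$ and by the identity on $\pi_0$. The standard intertwining integral then gives an operator $J_P(w,\lambda)\colon I_P(\pi_{M,\lambda})\to I_P(\pi_{M,w\lambda})$ for $\lambda\in\C^t$, and we put
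\[
R_P(w,\lambda)=\kappa^{-1}\gamma_A(0,\rho^\vee_{w^{-1}P|P}\circ\phi_{\pi_M,\lambda})\,J_P(w,\lambda).
\]
Here $\rho_{P'|P}$ is the adjoint action on $\widehat{\mathfrak n}'/\widehat{\mathfrak n}'\cap\widehat{\mathfrak n}$. For linear $G$, the constant $\kappa$ is the $\lambda$-factor of \cite[Section 1.7]{AGIKMS}. For metaplectic $G$ and tempered data, it is the constant giving the normalization of \cite{Is1}, which involves a Weil index and the root number of $\phi_w$. For non-tempered data we take its value at the tempered parameter obtained by deleting the exponents. It does not depend on $\pi_0$.

When $t=1$ and $w\ne1$, we write this as
\[
R(s;\tau,\pi_0)=r(s;\tau,\phi_{\pi_0})^{-1}J(s;\tau,\pi_0)\colon\tau_s\rtimes\pi_0\to\tau_{-s}\rtimes\pi_0.
\]
The factor $r$ depends on $\phi_{\pi_0}$ only through $\gamma_A(s,\phi_\tau\otimes\phi_{\pi_0}^\vee)^{-1}$. The operator $J(s;\tau,Y)$ makes sense for every $Y$ of finite length and is functorial in $Y$.

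We use the following facts in all ranks.
\begin{itemize}
\item[(T1)] If $\pi_M$ is tempered, then $I_P(\pi_M)=\bigoplus_{\Pi\in\LL(\pi_M)}\Pi$.
\item[(T2)] Let $\sigma$ be a tempered representation of a Levi subgroup and $\Phi=\rho^\vee_{P'|P}\circ\phi_{\sigma,\lambda}$. Then $J_{P|P'}(\sigma_\lambda)J_{P'|P}(\sigma_\lambda)$ equals $\gamma(0,\Phi,\psi_F)^{-1}\gamma(0,\Phi^\vee,\overline{\psi}_F)^{-1}$ up to a constant depending only on the measures. Hence the operators $R_{P'|P}=\gamma_A(0,\Phi)J_{P'|P}$ are transitive up to constants, and are holomorphic and invertible for imaginary $\lambda$.
\item[(T3)] If $\pi_M$ is tempered, then $R_P(w,0)$ acts on $\Pi\in\LL(\pi_M)$ by $\eta_\Pi(\phi_w)$.
\end{itemize}
For Theorem \ref{main2} we also use the tempered endoscopic character relations. All of this is in \cite[Chapters 1, 2]{Ar} and \cite{Mok}, completed by \cite{AGIKMS,HD}, for linear groups, and in \cite{GS,Luo,Is1,Is2} for metaplectic groups.

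\subsection{Main Theorem 1}
\begin{thm}\label{main1}
Keep the notation of Section \ref{sec.NIO}, with $\pi_0$ an arbitrary irreducible representation. Assume that the $\tau_i$ are self-dual, and that $\tau_1\times\dots\times\tau_t$ and all the $\tau_i\times\tau_i$ are irreducible.
\begin{enumerate}
\item If $\tau_i\rtimes\pi_0$ is semisimple or multiplicity-free, then $R(s;\tau_i,\pi_0)$ is holomorphic at $s=0$.
\item Suppose that $R(s;\tau_i,\pi_0)$ is holomorphic at $s=0$ for all $i\in I_w$. Then $R_P(w,\lambda)$ is holomorphic at $\lambda=0$. Its value is an involution which preserves every subrepresentation of $I_P(\pi_M)$, and it acts on each composition factor $\pi$ by
\begin{equation}\label{formula}
\eta_\pi(\phi_w)\cdot\left.\frac{\gamma_A(s,\phi_w\otimes\phi^\vee)}{\gamma_A(s,\phi_w\otimes\phi_\pi^\vee)}\right|_{s=0}.
\end{equation}
In particular, both factors are defined and are signs.
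\end{enumerate}
\end{thm}
The irreducibility and holomorphy assumptions hold whenever $\pi_M$ is unitary.

\subsection{$A$-packets via endoscopic character relations}
Let $F$ be non-archimedean. Write an $A$-parameter for $G$ as $\psi=\psi_\bad\oplus\psi_\good\oplus\psi_\bad^\theta$, where $\psi_\good=\bigoplus_{i}\psi_i$ collects the irreducible summands of good parity,
\[
\psi_i=\rho_i\boxtimes S_{a_i}\boxtimes S_{b_i}.
\]
Let $A_\psi=\bigoplus_i(\Z/2\Z)e_i$, and let $s_\psi$ be the sum of the $e_i$ with $b_i$ even. An element $u\in A_\psi$ gives a decomposition $\psi=\psi_+\oplus\psi_-$, where $\psi_-$ is the sum of the $\psi_i$ occurring in $u$. We write $\phi_\psi$ for the associated $L$-parameter and $\pi_\psi$ for the corresponding representation of a general linear group.

For a decomposition of an $L$-parameter for $G$ into two parameters of the same sign, put
\[
[\phi_+,\phi_-]=\sum_{\phi_\pi=\phi_+\oplus\phi_-}\eta_\pi(\phi_-)\,\II_\pi
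\]
in the Grothendieck group. Set $\ep(\phi)=\ep(\frac12,\phi)$ for metaplectic $G$, and $\ep(\phi)=1$ for linear $G$. A tilde denotes a Whittaker-normalized twisted character of a general linear group. By the tempered character relations and the compatibility of transfer with induction, passing from twisted characters to stable characters and then transferring to $G$ is the bilinear map
\[
\Trans\colon\tl\II_{\phi_+}\otimes\tl\II_{\phi_-}\mapsto\ep(\phi_-)[\phi_+,\phi_-].
\]
Put $\Theta(\psi,u)=\ep(\phi_{\psi_-})\Trans(\tl\pi_{\psi_+}\otimes\tl\pi_{\psi_-})$ if $\psi=\psi_\good$, and $\Theta(\psi,u)=\pi_{\psi_\bad}\rtimes\Theta(\psi_\good,u)$ in general. The $A$-packet and its characters are determined by
\[
\tag{{\bf ECR}}\label{ECR}
\Theta(\psi,u)=\sum_{\pi\in\Pi_\psi}\pair{s_\psi+u,\pi}_\psi\,\pi\qquad(u\in A_\psi).
\]
This combines the two relations of \cite[Section 1.6]{AGIKMS}, and it is the definition of \cite{Li} for metaplectic groups. We note two properties.
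\begin{itemize}
\item[(P1)] If $\phi_\pi=\phi_\psi$, the coefficient of $\pi$ in $\Theta(\psi,u)$ is $\eta_\pi(\phi_{\psi_-})$. This is a character of $u$, trivial at $s_\psi$.
\item[(P2)] If $\psi'$ is a self-dual $A$-parameter of a general linear group and $u\in A_\psi$, then $\Theta(\psi'\oplus\psi\oplus\psi',u)=\pi_{\psi'}\rtimes\Theta(\psi,u)$.
\end{itemize}
The first follows from (L). The second is the compatibility of twisted characters with induction, as in \cite[Proposition 2.4.3]{Ar}.

\subsection{Main Theorem 2}
As in \cite[Section 1.10]{AGIKMS}, let $\psi_M=\psi'_1\oplus\dots\oplus\psi'_t\oplus\psi_0$ be an $A$-parameter for $M$ with each $\psi'_i$ irreducible and self-dual. Let $\tau_i=\pi_{\psi'_i}$ and $\pi_0\in\Pi_{\psi_0}$. Replacing $\phi_{\pi_0}$ by $\phi_{\psi_0}$ in the normalizing factor gives Arthur's operator $R_P(w,\lambda;\psi_M)$. If $\psi$ is the parameter for $G$ given by $\psi_M$, let $s_w\in A_\psi$ be the sum of basis elements attached to the $\psi'_i$ of good parity with $i\in I_w$.

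\begin{thm}\label{main2}
Let $F$ be non-archimedean, let $G$ be linear or metaplectic, and let $\psi$ be any $A$-parameter for $G$.
\begin{enumerate}
\item There is a multi-set $\Pi_\psi$ with characters $\pair{\cdot,\pi}_\psi$ satisfying \eqref{ECR}. It is a set if $\psi=\psi_\good$.
\item For all $\pi\in\Pi_\psi$ and all $i$,
\[
\pair{e_i,\pi}_\psi=(-1)^{n(\phi_{\psi_i},\phi_\psi)-n(\phi_{\psi_i},\phi_\pi)}\,\eta_\pi(\phi_{\psi_i}).
\]
\item Suppose that $\psi$ is given by $\psi_M$. Then $\Pi_\psi$ consists of the constituents $\pi$ of the $I_P(\pi_M)$ with $\pi_0\in\Pi_{\psi_0}$, and $\pair{\cdot,\pi}_\psi$ extends $\pair{\cdot,\pi_0}_{\psi_0}$. For every $w$ fixing $\psi_M$, the operator $R_P(w,\lambda;\psi_M)$ is holomorphic at $\lambda=0$, and for every such $\pi$,
\[
\tag{{\bf LIR}}\label{LIR}
R_P(w,0;\psi_M)|_\pi=\pair{s_w,\pi}_\psi\cdot\mathrm{id}_\pi.
\]
\end{enumerate}
\end{thm}

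\section{Eigenvalues of intertwining operators}\label{sec.eigen}
Here we prove Theorem \ref{main1}. Until Section \ref{example}, the field $F$ may be archimedean.

\subsection{Langlands constituents}
We call the members of $\LL(\pi_M)$ the \emph{Langlands constituents} of $I_P(\pi_M)$. The next lemma is a version of the main diagram of \cite{AGIKMS} in which nothing is assumed to be unitary.

\begin{lem}\label{diagram}
Let $\pi_M$ be irreducible.
\begin{enumerate}
\item Each $\Pi\in\LL(\pi_M)$ occurs exactly once in $I_P(\pi_M)$.
\item Let the $\tau_i$ be self-dual and $w\pi_M\cong\pi_M$. Suppose that $R_P(w,\lambda)=f(\lambda)T(\lambda)$, where $f$ is a meromorphic function, $T$ is holomorphic at $0$, and $T(0)$ is invertible. Then $f$ is holomorphic and nonzero at $0$. For each $\Pi\in\LL(\pi_M)$, the operator $R_P(w,0)$ acts by $\eta_\Pi(\phi_w)$ on a subrepresentation having $\Pi$ as a quotient.
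\item If $\tau$ is irreducible and self-dual, then $R(-s;\tau,\pi_0)R(s;\tau,\pi_0)$ is a nonzero constant.
\end{enumerate}
\end{lem}
\begin{proof}
Write the standard module of $\pi_M$ as $\Ind_Q^M(\sigma_\nu)$ with $Q$ standard and $\sigma$ tempered. Put $P_1=QN$, and let $q\colon I_{P_1}(\sigma_{\nu+\lambda})\to I_P(\pi_{M,\lambda})$ be the quotient map. Let $L$ be the centralizer of $\nu$ in $G$, and let $P_\nu=LN_\nu$ be the parabolic subgroup for which $\nu$ is strictly dominant. Put
\[
P_0=\overline QN,\qquad P_2=(P_1\cap L)N_\nu,\qquad P_3=(P_1\cap L)\overline N_\nu.
\]
By (T1), $\Ind_{P_1\cap L}^L(\sigma)$ is a multiplicity-free sum $\bigoplus_{\Pi\in\LL(\pi_M)}\sigma_\Pi$, and $I_{P_2}(\sigma_\nu)=\bigoplus_\Pi\II_\Pi$. Set $a(\lambda)=q\circ R_{P_1|P_2}(\sigma_{\nu+\lambda})$.

Along the sequence $P_2,P_1,P_0,P_3$, each root positive on $\nu$ changes sign exactly once, and the roots of $L$ never do. So the three intertwining integrals converge at $\sigma_\nu$, and their composite is the sum of the Langlands operators of the $\II_\Pi$. The middle one factors through $q$. The normalizing factor of the first is finite and nonzero there, since $\sigma$ is tempered. Hence $a$ is holomorphic at $0$, and $a(0)$ is nonzero on each $\II_\Pi$. Thus $\Pi$ occurs in $I_P(\pi_M)$. It occurs only once by (L), because $I_{P_1}(\sigma_\nu)$ and $I_{P_2}(\sigma_\nu)$ have the same constituents. This proves (1).

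In (2), the element $\tl w$ normalizes $Q$ and fixes $\nu$ and the class of $\sigma$. In particular $\tl w\in L$. Let $\ell$ be left translation by $\tl w$ followed by the Whittaker-normalized isomorphism $w\sigma\cong\sigma$, and put
\[
R_1(\xi)=\kappa^{-1}\ell\circ R_{w^{-1}P_1|P_1}(\sigma_\xi).
\]
Pinned automorphisms preserve Jacquet integrals, so $R_P(w,\lambda)\circ q=q\circ R_1(\nu+\lambda)$. Together with (T2), this already gives (3), since in that case $\tl w^2$ is a central element of $M$ of finite order. By (T2) again, there is a constant $c$ such that
\[
R_1(\xi)R_{P_1|P_2}(\sigma_\xi)=R_{P_1|P_2}(\sigma_{w\xi})R_2(\xi),\qquad
R_2(\xi)=c\,\ell\circ R_{w^{-1}P_2|P_2}(\sigma_\xi).
\]

For $z\in\C$, the operator $R_2(z\nu+\lambda)$ is induced from an operator on $L$. That operator is holomorphic at $\lambda=0$, and it depends on $z$ only through the twist by the character $z\nu$ of $L$. Hence $R_2(z\nu)$ acts on $I_{P_\nu}(\sigma_{\Pi,z\nu})$ by a scalar independent of $z$. At $z=0$, the map $R_{P_1|P_2}(\sigma)$ is invertible and $R_1(0)$ is the normalized operator for the tempered representation $\Ind_Q^M(\sigma)$. Deleting the exponents of $\phi_w$ does not change which self-dual summands have odd multiplicity. So the scalar is $\eta_\Pi(\phi_w)$ by (T1) and (T3).

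At $z=1$ we obtain $f(\lambda)T(\lambda)a(\lambda)=a(w\lambda)R_2(\nu+\lambda)$. Both $T(\lambda)a(\lambda)$ and the right-hand side are holomorphic and nonzero at $0$, so the same holds for $f$. The subrepresentation $a(0)\II_\Pi$ has the required property.
\end{proof}

\subsection{Scalar operators}
Let $\tau$ be irreducible and self-dual. We call a nonzero representation $Y$ of finite length \emph{$\tau$-scalar} if the leading term of $J(s;\tau,Y)$ at $s=0$ has the form $cs^m\cdot\mathrm{id}$. We then put $j(\tau,Y)=cs^m$. Every nonzero subquotient of such a $Y$ is $\tau$-scalar with the same $j$. If $\tau\rtimes Y$ is irreducible, then $Y$ is $\tau$-scalar.

\begin{lem}\label{value}
If $\pi$ is irreducible and $\tau$-scalar, then $\eta_\pi(\phi_\tau)$ is defined, and $j(\tau,\pi)$ is the leading term of $\eta_\pi(\phi_\tau)r(s;\tau,\phi_\pi)$.
\end{lem}
\begin{proof}
By Lemma \ref{diagram} (2), $R(s;\tau,\pi)$ is holomorphic at $0$, and its value is the scalar $\eta_\Pi(\phi_\tau)$ for every $\Pi\in\LL(\tau\boxtimes\pi)$. If some $\mu$ of good parity had odd multiplicity in $\phi_\tau$ without occurring in $\phi_\pi$, then $\eta_\Pi(\phi_\tau)$ would take both signs. So this scalar is $\eta_\pi(\phi_\tau)$.
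\end{proof}

\begin{lem}\label{commute}
Suppose that $\tau\times\delta$ is irreducible, and fix an isomorphism $\iota\colon\tau\times\delta\to\delta\times\tau$. There is a monomial $h(s)\neq0$ with the following property. If $Y$ is a representation of $G_0$ of finite length and $J(s;\tau,Y)$ has leading term $s^mA$, then $J(s;\tau,\delta\rtimes Y)$ has leading term
\[
h(s)s^m\,\iota^{-1}(1_\delta\rtimes A)\iota.
\]
In particular, if $Y$ is $\tau$-scalar, so is $\delta\rtimes Y$, and $j(\tau,\delta\rtimes Y)=h(s)j(\tau,Y)$.
\end{lem}
\begin{proof}
The Weyl element defining $J(s;\tau,\delta\rtimes Y)$ is a reduced product of three elements. Correspondingly, the operator is a constant times the composite
\[
\tau_s\times\delta\rtimes Y\to\delta\times\tau_s\rtimes Y\to\delta\times\tau_{-s}\rtimes Y\to\tau_{-s}\times\delta\rtimes Y,
\]
whose middle arrow is $1_\delta\rtimes J(s;\tau,Y)$. By Schur's lemma, the leading coefficients of the outer arrows are nonzero multiples of $\iota$ and $\iota^{-1}$.
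\end{proof}

\subsection{Proof of Theorem \ref{main1}}
\emph{Step 1.} Let $\tau=\tau_i$, and let $A$ be the leading coefficient of $R(s;\tau,\pi_0)$. Apply Lemma \ref{commute} with $\delta=\tau$ and $\iota=\mathrm{id}$. It shows that the leading term of $J(s;\tau,\tau\rtimes\pi_0)$ is
\begin{equation}\label{double}
g(s)\cdot(1_\tau\rtimes A)
\end{equation}
for a monomial $g$. By functoriality, this preserves $\tau\rtimes Y$ for every subrepresentation $Y\subset\tau\rtimes\pi_0$. Evaluating functions at the identity shows that $A$ preserves $Y$. So $A$ acts on each composition factor $\pi'$ by a scalar $a(\pi')$.

Suppose that $R(s;\tau,\pi_0)$ has a pole. Then $A^2=0$ by Lemma \ref{diagram} (3), so all the $a(\pi')$ vanish. Since $A\ne0$, the representation $\tau\rtimes\pi_0$ is not semisimple. It is not multiplicity-free either, since $A$ embeds the quotient by $\ker A$ into $\ker A$. This proves (1).

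Now suppose that there is no pole. Then $A=R(0;\tau,\pi_0)$, and $A^2$ is a nonzero scalar. By \eqref{double}, each composition factor $\pi'$ is $\tau$-scalar, with $j(\tau,\pi')=a(\pi')g(s)$.

\emph{Step 2.} Write $w$ as a permutation times the sign changes at the indices $i\in I_w$. The sign change at $i$ is conjugate, by a permutation, to the sign change in the last position. So, up to a scalar meromorphic function, $R_P(w,\lambda)$ is a composite of operators exchanging two general linear factors and of operators induced from $R(\lambda_i;\tau_i,\pi_0)$ with $i\in I_w$.

Each exchange operator depends on one linear form in $\lambda$, and its leading coefficient is invertible because $\tau_i\times\tau_j$ is irreducible. Every automorphism of $\tau_1\times\dots\times\tau_t$ is a scalar. Hence $R_P(w,\lambda)=f(\lambda)T(\lambda)$, with $T$ holomorphic at $0$ and
\[
T(0)=\prod_{i\in I_w}A_i,\qquad A_i=\iota_i^{-1}\bigl(1\rtimes R(0;\tau_i,\pi_0)\bigr)\iota_i,
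\]
where $\iota_i$ is an isomorphism moving $\tau_i$ to the last position. By Lemma \ref{diagram} (2), $f$ is holomorphic and nonzero at $0$.

\emph{Step 3.} A composition factor $\pi$ of $I_P(\pi_M)$ lies in $(\bigtimes_{j\ne i}\tau_j)\rtimes\pi'$ for a composition factor $\pi'$ of $\tau_i\rtimes\pi_0$, and there $A_i$ is the scalar $a(\pi')$. By Step 1 and Lemma \ref{commute}, $\pi$ is $\tau_i$-scalar and $j(\tau_i,\pi)=a(\pi')g_i(s)$, with $g_i$ independent of $\pi$. By Lemma \ref{value}, the eigenvalue is
\[
a(\pi')=\eta_\pi(\phi_{\tau_i})\,\frac{r(s;\tau_i,\phi_\pi)}{g_i(s)}\Big|_{s=0}.
\]
It depends only on the isomorphism class of $\pi$. Since $A_i^2$ is a nonzero scalar, $I_P(\pi_M)$ is the sum of the eigenspaces of $A_i$, and these have no constituent in common. So $A_i$ preserves every subrepresentation. In particular the $A_i$ commute, and $R_P(w,0)^2$ is a scalar.

Langlands constituents have parameter $\phi$, so $r(s;\tau_i,\phi)/g_i(s)$ is finite and nonzero at $0$. Multiplying over $i\in I_w$, we find that $R_P(w,0)$ acts on $\pi$ by \eqref{formula} times a constant independent of $\pi$. By Lemma \ref{diagram} (2), it acts on a Langlands constituent $\Pi$ by the sign $\eta_\Pi(\phi_w)$. Hence the constant is $1$ and $R_P(w,0)^2=1$. \qed

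\subsection{An example}\label{example}
The condition on $\tau\times\tau$ cannot be removed. Let $F$ be $p$-adic, and let $\rho$ be a unitary character of $F^\times$ with $\rho^2$ ramified. On the line of $\rho$, consider the multi-segments
\begin{align*}
\mathfrak m&=[1,2]+[2,4]+[3,3]+[4,5],\\
\mathfrak n&=[1,2]+[2,3]+[3,4]+[4,5]+[1,4]+[2,5],
\end{align*}
and the Langlands quotient $\xi=L(\mathfrak m)$. By Leclerc \cite{Le}, $\xi\times\xi$ has length two, with constituents $L(2\mathfrak m)$ and $L(\mathfrak n)$. Take $\tau=\xi\times\xi^\theta$, and let $\pi_0$ be the trivial representation of $\SO_1$.

Since $\rho^2$ is ramified, there is a holomorphic family of isomorphisms $\tau_s\rtimes\pi_0\cong\xi_s\times\xi_{-s}\rtimes\pi_0$, and $L(2\mathfrak m)\rtimes\pi_0$ and $L(\mathfrak n)\rtimes\pi_0$ are irreducible and distinct. The multiplicity-free case of Step 1 did not use $\tau\times\tau$, so $R(0;\tau,\pi_0)$ exists. Up to a scalar, it is induced from the leading coefficient of $\xi_s\times\xi_{-s}\to\xi_{-s}\times\xi_s$. This is not a scalar, because $\xi\times\xi$ is reducible \cite[Corollary 2.7]{LM}. So the two eigenvalues of $R(0;\tau,\pi_0)$ are opposite.

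On the other hand, for $\pi=L(\mathfrak n)\rtimes\pi_0$, the number $n(\phi_\tau,\phi_\pi)$ counts the linked pairs in $\mathfrak m\times\mathfrak n$. It equals $3+2+2+3=10$. The corresponding number for $2\mathfrak m$ is also even. By \eqref{gamma}, the expression \eqref{formula} is $1$ on both constituents.

\section{Separated parameters}\label{sec.sep}
From now on $F$ is non-archimedean. This section treats the parameters whose summands are far apart.

\subsection{Derivatives}\label{sec.der}
We often write $x$ for a supercuspidal representation $\rho|\cdot|_E^x$, with $\rho$ unitary and understood from the context. Let $\Delta(x,y)$ denote the essentially discrete series with segment $[-y,x]_\rho$, or its parameter. Put $\mu_x=\Delta(x,x)=\rho\boxtimes S_{2x+1}$. A line $x+\Z$ is \emph{good} if the $\mu_x$ on it have good parity.

Let $D_x\pi$ be the coefficient of $\rho|\cdot|^x$ in the semisimplified Jacquet module of $\pi$. For general linear groups, $D_x$ refers to the left factor, and $\tl D_x$ is its twisted analogue \cite[Section C.2]{AGIKMS}. We use Tadi\'c's formula for the Jacquet modules of $\tau\rtimes\pi$ (\cite[Theorem C.1.1]{AGIKMS}, \cite{HM}). For positive $x,y,y'$ on a self-dual line, it gives
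\begin{multline}\label{leibniz}
D_x(\Delta(y,y')\rtimes\pi)=\delta_{xy}\,\Delta(y-1,y')\rtimes\pi\\
+\delta_{xy'}\,\Delta(y,y'-1)\rtimes\pi+\Delta(y,y')\rtimes D_x\pi.
\end{multline}
For $x\ne0$, the highest $x$-derivative of an irreducible representation of $G$ is irreducible and determines it \cite[Lemma C.2.2]{AGIKMS}; the proof uses only Tadi\'c's formula. So if such a $D_x$ kills a virtual representation, it kills each of its constituents.

Transfer is compatible with Jacquet functors:
\begin{equation}\label{transfer}
D_x\circ\Trans=\Trans\circ(\tl D_x\otimes1+\alpha\cdot1\otimes\tl D_x).
\end{equation}
Here $\alpha=1$ for linear groups (\cite[Section 6, Appendix C]{X1}, \cite[Sections C.3, C.4]{AGIKMS}), and $\alpha=\omega_\rho(-1)$ for metaplectic groups \cite[Theorem 3.1]{CF}.

Let $\phi$ be a multiplicity-free sum of irreducible parameters of good parity. If $x>0$ and $\mu_x\subset\phi$, let $\phi^x$ be obtained by replacing $\mu_x$ with $\mu_{x-1}$. Then $\tl D_x\tl\pi_\phi=\tl\pi_{\phi^x}$ \cite[Corollary C.4.2]{AGIKMS}. In all other cases $\tl D_x\tl\pi_\phi=0$. For two such parameters, \eqref{transfer} becomes
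\begin{equation}\label{discrete}
D_x[\phi_+,\phi_-]=[\phi_+^x,\phi_-]+\epsilon_x[\phi_+,\phi_-^x],
\end{equation}
where undefined terms are omitted. We have $\epsilon_x=1$ unless $G$ is metaplectic, $\rho$ is trivial and $x=\frac12$, in which case $\epsilon_x=-1$. This follows from
\begin{equation}\label{root}
\ep(\tfrac12,\rho\boxtimes S_a)=\ep(\tfrac12,\rho)^a\det(-\mathrm{Frob}\mid\rho^{I_F})^{a-1}\qquad(a\ge1).
\end{equation}

Fourier inversion in \eqref{discrete} gives $D_x\sigma$ for a discrete series $\sigma$. It is zero unless $x>0$ and $\mu_x\subset\phi_\sigma$. In that case it is obtained by replacing $\mu_x$ with $\mu_{x-1}$ and keeping the sign, except that it vanishes if $\mu_{x-1}$ already occurs with the opposite sign. Here $\mu_{-1/2}=0$ is deemed to occur with the sign $\epsilon_{1/2}$. Iterating this rule, and using (T1) to remove repeated summands, one reaches the supercuspidal representation $\sigma_c$ of a group in the tower which underlies $\sigma$. We call $\sigma_c$ the \emph{partial cuspidal support}. We obtain the following.
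\begin{itemize}
\item[(C1)] The general linear part of the cuspidal support of a discrete series lies on good lines. The infinitesimal parameter of any irreducible representation is the one given by its cuspidal support.
\item[(C2)] Fix a good line. Read the signs $\eta_\sigma(\mu_x)$ on it, in increasing order of $x$, as a word in the infinite dihedral group $\mathbf D$ generated by two involutions $+$ and $-$. The resulting element of $\mathbf D$ agrees with the one for $\sigma_c$, up to left multiplication by a generator that depends only on the line.
\end{itemize}

For a $\tau$-scalar irreducible $\pi$, put
\[
e(\tau,\pi)=(-1)^{n(\phi_\tau,\phi_\pi)}\eta_\pi(\phi_\tau).
\]
Lemma \ref{value} and \eqref{gamma} show:
\begin{itemize}
\item[(E)] $j(\tau,\pi)/e(\tau,\pi)$ depends only on $\tau$ and the infinitesimal parameter of $\pi$.
\end{itemize}

\subsection{Clans}
For $\psi_i=\rho_i\boxtimes S_{a_i}\boxtimes S_{b_i}$, put $B_i=\frac{a_i-b_i}2$ and $A_i=\frac{a_i+b_i}2-1$. Its \emph{block} is $X_i=\{B_i,B_i+1,\dots,A_i\}$, on a line of $\rho_i$. The Speh representation $\pi_{\psi_i}$ has parameter $\bigoplus_{x\in X_i}\Delta(x,A_i+B_i-x)$, and $D_x\pi_{\psi_i}=0$ unless $x=B_i$ \cite{KL}. We call $\psi$ \emph{separated} if $\psi=\psi_\good$, all the $B_i$ are positive, and the blocks are disjoint. Fix such a $\psi$. If $x,y$ lie in one block and $x',y'$ in another, then $\Delta(x,y)$ and $\Delta(x',y')$ are unlinked.

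\begin{lem}\label{saturate}
Fix a block $X$, a subset $Y$ of the union of the other blocks, and signs $\eta_0$ on the summands of $\phi_0=\bigoplus_{y\in Y}\mu_y$. Let $\BB$ be the set of irreducible representations $\pi$ of groups in the tower such that $\eta_\pi$ extends $\eta_0$ and $\phi_\pi=\phi_0\oplus\phi'$, where $\phi'$ is a sum of $\Delta(x,x')$ with $x,x'\in X$. Define the \emph{weight} of $\pi$ to be the function on $X$ counting the summands $\Delta(x,\cdot)$ of $\phi'$. If $\pi\in\BB$, then all constituents of $\II_\pi$ lie in $\BB$ and have the same weight.
\end{lem}
\begin{proof}
Write $\II_\pi=\delta_1\times\dots\times\delta_r\rtimes\sigma$ with $\sigma$ tempered and $\delta_k$ essentially discrete. Let $\pi'$ be a constituent. By Tadi\'c's formula and Casselman's criterion, $D_x\pi'=0$ for $x<0$. Hence every summand $\Delta(x,x')$ of $\phi_{\pi'}$ has $x,x'\ge0$. Indeed, otherwise we could order the segments in the Langlands embedding of $\pi'$ by increasing upper end and obtain $D_x\pi'\ne0$ for some $x<0$.

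For such a parameter, the multiplicity of a point $z\ge0$ in the infinitesimal parameter is the number of summands $\Delta(x,\cdot)$ on its line with $x\ge z$. By (C1), $\phi_\pi$ and $\phi_{\pi'}$ therefore have the same upper ends, and by self-duality the same lower ends.

Let $y\in Y$ and $\delta=\Delta(y,y)$. By (T1), $\delta\rtimes\sigma$ is irreducible. By Lemma \ref{commute}, $\II_\pi$ is $\delta$-scalar. So $\mu_y\subset\phi_{\pi'}$ by Lemma \ref{value}. Thus $\phi_{\pi'}$ has the required form and weight. In particular $n(\mu_y,\phi_{\pi'})=0$, and (E) gives $\eta_{\pi'}(\mu_y)=\eta_\pi(\mu_y)$.
\end{proof}

A \emph{clan} $\gamma$ is an involution $v$ of $\bigsqcup_iX_i$ preserving each block, together with a sign at each fixed point. For linear $G$ we require the product of the signs to be $1$. The orbits of size two are called \emph{arcs}. Let $\pi_\gamma$ be the representation with parameter $\phi_v=\bigoplus_x\Delta(x,v(x))$ and these signs, and let $\II_\gamma$ be its standard module. Thus $\phi_\psi=\phi_{v_0}$, where $v_0$ reverses each block. Let $l(\gamma)=l(v)$ be half the sum of the number of arcs and the number of inversions within the blocks.

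The \emph{type} of $\gamma$ is $g=(g_i)$, where $g_i\in\mathbf D$ is the word of signs in $X_i$. Each type contains a unique \emph{normal} clan $\gamma_g$. In each block, its fixed points form a centred interval with alternating signs, and $v=v_0$ outside that interval. Put $\pi_g=\pi_{\gamma_g}$. These are examples of the ladder representations of \cite{At2}.

The normal clan is the unique clan of largest norm in its type. Indeed, $\|\pi_\gamma\|^2$ is a sum over the arcs $\{x,y\}$ of $(x+y+1)(x-y)^2$, times a positive constant depending on the block. It increases when two non-nested arcs in a block are re-paired to be nested, when an end of an arc is moved outwards past an adjacent fixed point, and when two adjacent equal signs are replaced by an arc. These operations preserve the type, and one of them applies to every clan that is not normal.

Since the length of $g_i$ is congruent to $b_i$ modulo $2$, (C2) gives:
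\begin{itemize}
\item[(C3)] Two clans which agree outside one block, and whose representations have the same partial cuspidal support, have the same type.
\end{itemize}

\begin{lem}\label{type}
Every constituent of $\II_\gamma$ is $\pi_{\gamma'}$ for a clan $\gamma'$ of the same type as $\gamma$.
\end{lem}
\begin{proof}
If all arcs lie in one block, this follows from Lemma \ref{saturate} and (C3). In general we use induction on the norm. Write $\II_\gamma\cong(\bigtimes_iT_i)\rtimes\sigma$, where $T_i$ is built from the arcs in $X_i$. Factors from different blocks commute. So we may apply the Langlands operators of the $T_i\rtimes\sigma$ one after another. This gives a map from $\II_\gamma$ to the costandard module of $\pi_\gamma$, whose image is $\pi_\gamma$ or zero.

Any other constituent therefore lies in the kernel of one of the steps. So it occurs in $(\bigtimes_{j\ne i}T_j)\rtimes\II_{\pi'}$ for some $i$ and some constituent $\pi'$ of $T_i\rtimes\sigma$ other than the Langlands quotient. Apply the first case to the separated parameter made of $\psi_i$ and the $\mu_y$ for the fixed points $y\notin X_i$. It shows that this induced representation has the same constituents as some $\II_{\gamma'}$, with $\gamma'$ of the same type and of smaller norm.
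\end{proof}

Call a virtual representation \emph{reduced} if it is killed by $D_x$ whenever $x$ and $x-1$ lie in the same block. All its constituents are then reduced.

\begin{lem}\label{reduced}
If $\sum_\gamma f(\gamma)\II_\gamma$ is reduced, then $(-1)^{l(\gamma)}f(\gamma)$ depends only on the type of $\gamma$. If $\pi_\gamma$ is reduced, then $\gamma$ is normal.
\end{lem}
\begin{proof}
Let $x-1$ and $x$ lie in a block. By \eqref{leibniz} and the rule for discrete series, there are four cases.
\begin{enumerate}
\item Both points are fixed, with opposite signs. Then $D_x\II_\gamma=0$.
\item Both are fixed, with the same sign. Then $D_x\II_\gamma$ is the standard module in which $\mu_{x-1}$ occurs twice, with that sign.
\item They form an arc. Then $D_x\II_\gamma$ is the sum of the two standard modules in case (2).
\item The set $\{x-1,x\}$ is not stable under $v$. Let $\gamma'\ne\gamma$ be obtained by exchanging the two points. Then $D_x\II_\gamma=D_x\II_{\gamma'}$ is a standard module which arises from no other clan.
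\end{enumerate}
Hence $f$ changes sign under two moves: the exchange in (4), and the replacement of two adjacent equal signs by an arc. Both preserve the type and change $l$ by one. Using the first move, the ends of the arcs can be placed anywhere in the block without changing the order of the signs. Using both, any clan can be brought to normal form. This proves the first assertion.

By Lemma \ref{type} and (L), $\pi_\gamma$ is $\II_\gamma$ plus a combination of $\II_{\gamma'}$ of smaller norm. If $\pi_\gamma$ is reduced, the normal clan of its type occurs in this expression. That clan has the largest norm, so it is $\gamma$.
\end{proof}

\subsection{The packets}
\begin{prop}\label{packet}
Let $\psi$ be separated. Then \eqref{ECR} holds with $\Pi_\psi=\{\pi_g\}$, where $g$ runs over all types and $\pair{e_i,\pi_g}_\psi$ is the product of the signs of $\gamma_g$ in $X_i$. Each $\pi_g$ is reduced, and it satisfies the formula of Theorem \ref{main2} (2).
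\end{prop}
\begin{proof}
By \eqref{transfer}, all the $\Theta(\psi,u)$ are reduced. By \cite[Theorem 7.1]{Z}, we can write $\tl\pi_\psi=\sum_vc(v)\tl\II_{\phi_v}$, where $v$ runs over the block-preserving involutions. Then $\Theta(\psi,0)=\sum_\gamma c(v)\II_\gamma$. The clans with only plus signs all have the same type, so Lemma \ref{reduced} gives $c(v)=(-1)^{l(v_0)-l(v)}$. The same holds for $\psi_\pm$, which are separated parameters for linear groups up to a twist by a character. Also $\ep(\phi_v)$ does not depend on $v$, by \eqref{root}, and likewise for $\psi_-$.

So, for $\gamma$ of type $g$, the coefficient of $\II_\gamma$ in $\Theta(\psi,u)$ is
\[
(-1)^{l(v_0)-l(\gamma)}\pair{u,\pi_g}_\psi.
\]
By Lemmas \ref{type} and \ref{reduced}, only the $\pi_g$ can occur in $\Theta(\psi,u)$. The coefficient of $\pi_g$ is that of $\II_{\gamma_g}$, since $\gamma_g$ has the largest norm in its type. It is nonzero, so $\pi_g$ is reduced.

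Let $r_i\equiv b_i\bmod2$ be the number of fixed points of $\gamma_g$ in $X_i$. Then $l(v_0)-l(\gamma_g)=\sum_i\lfloor r_i^2/4\rfloor$. If $r_i$ is odd, then $\lfloor r_i^2/4\rfloor$ is even, and $\pair{e_i,\pi_g}_\psi$ is the sign at the centre of $X_i$, which is $\eta_{\pi_g}(\phi_{\psi_i})$. If $r_i$ is even, then $\eta_{\pi_g}(\phi_{\psi_i})=1$, and
\[
(-1)^{\lfloor r_i^2/4\rfloor}=(-1)^{r_i/2}=\pair{e_i,\pi_g}_\psi.
\]
Thus $(-1)^{l(v_0)-l(\gamma_g)}=\pair{s_\psi,\pi_g}_\psi$, which proves \eqref{ECR}.

Finally, let $x\in X_i$. The segment $\Delta(x,v_0(x))$ is preceded by $x-B_i$ segments of $\phi_{\psi_i}$, and $\Delta(x,x)$ by $\min(x,v_0(x))-B_i$ of them. Summing over the fixed points gives
\[
n(\phi_{\psi_i},\phi_\psi)-n(\phi_{\psi_i},\phi_{\pi_g})=(r_i-1)+(r_i-3)+\dots=\lfloor r_i^2/4\rfloor.
\]
With the previous paragraph, this proves the last assertion.
\end{proof}

\subsection{Irreducibility}
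\begin{prop}\label{irred}
\begin{enumerate}
\item If $\psi$ is separated, every member of $\Pi_\psi$ is $\pi_{\psi_i}$-scalar for every $i$.
\item Let $\psi'=\rho\boxtimes S_a\boxtimes S_b$ be self-dual but not of good parity, with $a>b$. Then $\pi_{\psi'}\rtimes\sigma$ is irreducible for every supercuspidal $\sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Put $\tau=\pi_{\psi_i}$, $X=X_i$ and $b=b_i$. The representation $\pi_g$ is a constituent of $(\bigtimes_{j\ne i}T_j)\rtimes\pi'$, where $\pi'$ is obtained by deleting the arcs outside $X$. By Lemma \ref{commute} it suffices to treat $\pi'$. So we may assume that all other blocks are points. We show that $\tau\rtimes\pi_g$ is then irreducible.

Let $\phi_0$ and $\eta_0$ be given by $\gamma_g$ outside $X$, and let $\BB$ be as in Lemma \ref{saturate}. Let $K$ be the complex span of the members of $\BB$ whose total weight is congruent to $b$ modulo $2$. By that lemma, their standard modules form another basis of $K$.

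We compare $K$ with a free module. Let $\widehat K$ have as a basis all pairs $(\phi',\eta')$, where $\phi'$ is a self-dual sum of $\Delta(x,y)$ with $x,y\in X$, and $\eta'$ is any choice of signs on its distinct self-dual summands. Let $\RR=\C[z_{xy}\mid x,y\in X]$ with $z_{xy}=z_{yx}$. The variable $z_{xy}$ acts on $\widehat K$ by adding $\Delta(x,y)\oplus\Delta(y,x)$ and summing over the extensions of $\eta'$. For $S,T\subset X$, put $\phi_S=\bigoplus_{x\in S}\mu_x$ and
\[
[S,T]=\sum_{\eta'}\eta'(\phi_T)\,(\phi_S\oplus\phi_T,\eta').
\]
These elements form an $\RR$-basis of $\widehat K$. This can be checked for each $\mu_x$ separately. Indeed, if $(k,\pm)$ records its multiplicity and sign, then
\[
1,\qquad(1,+)+(1,-),\qquad(1,+)-(1,-),\qquad(2,+)-(2,-)
\]
form a basis over $\C[z_{xx}]$.

For $x\in X$ with $x>B_i$, define $D_x$ on $\widehat K$ by \eqref{leibniz} and \eqref{discrete}; here $\epsilon_x=1$. The parity of the total weight and the involution $[S,T]\mapsto[T,S]$ commute with $\RR$ and with the $D_x$. This involution acts on $(\phi',\eta')$ by $\eta'(\phi')$. Hence adjoining $(\phi_0,\eta_0)$ and taking standard modules identifies a direct summand of $\widehat K$ with $K$. Under this identification, $z_{xy}$ is $\Delta(x,y)\rtimes{}$ and $D_x$ is the derivative. By Tadi\'c's determinantal formula for Speh representations \cite{Ta}, the operator $\tau\rtimes{}$ is multiplication by $\pm d$, where $d=\det(z_{xy})$.

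Let $V$ have a basis $(\mathbf e_x)_{x\in X}$, and identify
\[
\widehat K=\mathrm{Sym}(\mathrm{Sym}^2V)\otimes\textstyle\bigwedge V\otimes\bigwedge V,
\]
taking wedge products in increasing order. Let $E_x\in\mathfrak{gl}(V)$ be the root vector sending $\mathbf e_x$ to $\mathbf e_{x-1}$. Then $D_x$ is $E_x$ plus an operator which raises the degree in $\RR$. The extra term occurs when $S$ or $T$ contains both $x$ and $x-1$. Multiplication by $d$ is injective and commutes with $E_x$ and $D_x$.

The $\GL(V)$-module $\mathrm{Sym}(\mathrm{Sym}^2V)$ is the multiplicity-free sum of the irreducible modules whose Young diagrams have even rows. By Pieri's rule, its tensor product with $\bigwedge V$ contains each irreducible polynomial module exactly once. Applying Pieri's rule again, $\widehat K$ contains $\det^m$ exactly $b+1$ times for every $m\ge1$. So multiplication by $d$ maps the highest weight vectors of constant weight $1$ onto those of constant weight $3$. By complete reducibility, $\widehat K/d\widehat K$ has no highest weight vector of constant weight $3$. Passing to the component of lowest degree, we see that it has no nonzero vector of that weight killed by all the $D_x$. The same holds for the direct summand $K/dK$.

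Now $\tau\rtimes\pi_g=\pm d\pi_g$ is reduced. Any constituent $\Pi$ is therefore a reduced element of $K$ of constant weight $3$. So $\Pi=\tau\rtimes\Theta$ for a reduced $\Theta\in K$ of constant weight $1$. By Lemma \ref{reduced}, $\Theta$ is a combination of representations $\pi_{g'}$, and these have distinct partial cuspidal supports by (C3). Since $\Pi$ has the partial cuspidal support of $\pi_g$, it is a multiple of $\tau\rtimes\pi_g$ in the Grothendieck group. Some constituent of $\tau\rtimes\pi_g$ has multiplicity one by Lemma \ref{diagram} (1). Hence $\tau\rtimes\pi_g$ is irreducible.

(2) Let $X$ be the block of $\psi'$, and define $\RR$ and $d$ as above. The line of $X$ is not good. By (T1), the monomials of $\RR$ applied to $\sigma$ give distinct standard modules. By (C1), the only discrete series that can underlie a constituent of one of them is $\sigma$. The first two paragraphs of the proof of Lemma \ref{saturate} then show that $\RR\sigma\cong\RR$ is spanned by irreducible representations. On this space $D_x=E_x$, and the highest weight vectors of constant weight $2$ are the multiples of $d$. So every constituent of $\pi_{\psi'}\rtimes\sigma=\pm d\sigma$ is a multiple of it, and we conclude as in (1).
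\end{proof}

\section{The general case}\label{sec.general}
We now lower the blocks one step at a time and finish the proof of Theorem \ref{main2}.

\subsection{Descent of packets}
Fix a self-dual $\rho\boxtimes S_a\boxtimes S_b$ with block $\{B,\dots,A\}$, and put $Z=\{B+1,\dots,A+1\}$. For $B\le C\le A+1$, let $\zeta_C$ be the irreducible subrepresentation of $\rho|\cdot|^{B+1}\times\dots\times\rho|\cdot|^{C}$. Put $\zeta=\zeta_{A+1}$ and $D_Z=D_{A+1}\circ\dots\circ D_{B+1}$. Call a representation \emph{$Z$-reduced} if it is killed by $D_x$ for all $x\in Z$. We need two computations of Jacquet modules.
\begin{itemize}
\item[(J1)] Let $\tau$ and $\tau^+$ be attached to $\rho\boxtimes S_a\boxtimes S_b$ and $\rho\boxtimes S_{a+2}\boxtimes S_b$. In the Jacquet modules of $\tau^+$, a left factor supported in $Z$ is some $\zeta_C$. The part in which the left and right factors have the supports of $\zeta$ and $\zeta^\theta$ is $\zeta\boxtimes\tau\boxtimes\zeta^\theta$.
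\item[(J2)] Let $\pi$ be irreducible and $Z$-reduced. In the Jacquet modules of $\zeta\rtimes\pi$ along maximal parabolic subgroups, a general linear factor supported in $Z$ is some $\zeta_C$. The part with $C=A+1$ is $\zeta\boxtimes\pi$. Hence $\zeta\rtimes\pi$ has a unique irreducible subrepresentation $\pi^+$, and $D_Z\pi^+=\pi$.
\end{itemize}
For (J1), the Jacquet modules of a ladder are obtained by cutting its segments at strictly increasing points \cite{KL}. To avoid the point $B$, at most one point can be cut from the top of the lowest segment, and hence of each segment. Once a segment is left uncut, so are all later ones. The right factors are handled symmetrically. Statement (J2) follows from Tadi\'c's formula: $\pi$ contributes nothing, and any contribution from $\zeta^\theta$ contains the point $-(A+1)$, which is not in $Z$ since $A+B\ge0$.

Let $\psi=\psi_\good$, and take $\rho\boxtimes S_a\boxtimes S_b$ to be one of its summands $\psi_i$. Let $\psi^+$ be obtained by replacing $a_i$ with $a_i+2$. We call this step \emph{admissible} if none of the points $\rho_j|\cdot|^{B_j}$ lies in $Z$. We identify $A_{\psi^+}$ with $A_\psi$, so that $s_{\psi^+}=s_\psi$.

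\begin{prop}\label{descent}
Suppose that the step is admissible and that a set $\Pi_{\psi^+}$ satisfies \eqref{ECR}. Then the nonzero $\pi=D_Z\pi^+$ with $\pi^+\in\Pi_{\psi^+}$ are irreducible, $Z$-reduced and distinct, and $\pi^+\hookrightarrow\zeta\rtimes\pi$. They form a set $\Pi_\psi$ satisfying \eqref{ECR}, with $\pair{\cdot,\pi}_\psi=\chi\cdot\pair{\cdot,\pi^+}_{\psi^+}$ for a character $\chi$ independent of $\pi$.
\end{prop}
\begin{proof}
The $\pi_{\psi_j}$ are $Z$-reduced. By (J1), the twisted derivative along $Z$ of the factor $\tl\pi_{\psi^+_\pm}$ containing the $i$-th summand is the twisted character of an extension of $\pi_{\psi_\pm}$. So it is $\tl\pi_{\psi_\pm}$ up to sign. By \eqref{transfer}, there are signs $\chi(u)$ such that
\begin{equation}\label{down}
\sum_{\pi^+\in\Pi_{\psi^+}}\pair{u,\pi^+}_{\psi^+}D_Z\pi^+=\chi(u)\,\Theta(\psi,s_\psi+u).
\end{equation}
Choose $\pi_*$ with $\phi_{\pi_*}=\phi_\psi$, and compare its coefficients using (P1). At $u=0$, the left-hand side gives a non-negative integer and the right-hand side gives a sign. So $\pi_*$ occurs in exactly one $D_Z\pi^+$, and only once. For general $u$, the comparison now expresses $\chi$ as a quotient of two characters.

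By \eqref{transfer}, $\Theta(\psi,s_\psi)$ is $Z$-reduced, and $\Theta(\psi^+,s_\psi)$ is killed by $D_x$ for $x\in Z\setminus\{B+1\}$. Both have non-negative coefficients, so the same holds for their constituents. Suppose that $D_Z\pi^+\ne0$. By Frobenius reciprocity,
\[
\pi^+\hookrightarrow\rho|\cdot|^{B+1}\times\dots\times\rho|\cdot|^{A+1}\rtimes\pi
\]
for a constituent $\pi$ of $D_Z\pi^+$, which is $Z$-reduced. Every constituent of the general linear factor other than $\zeta$ has a nonzero derivative at some $x\in Z\setminus\{B+1\}$. Hence $\pi^+\hookrightarrow\zeta\rtimes\pi$. By (J2), $D_Z\pi^+=\pi$, and $\pi$ determines $\pi^+$. Now \eqref{down} is \eqref{ECR} for $\psi$.
\end{proof}

\subsection{Descent of operators}
\begin{prop}\label{operators}
Let $(\tau^+,\tau)$ be as in \textup{(J1)}, or let $\tau^+=\tau$ be irreducible, self-dual and $Z$-reduced. Let $(\pi^+,\pi)$ be as in \textup{(J2)}, or let $\pi^+=\pi$ be irreducible and $Z$-reduced. If $\pi^+$ is $\tau^+$-scalar, then $\pi$ is $\tau$-scalar. In each of these cases, $j(\tau,\pi)/j(\tau^+,\pi^+)$ depends on $\pi$ only through its infinitesimal parameter.
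\end{prop}
\begin{proof}
Embed $\tau^+_s\rtimes\pi^+$ in the representation induced from
\[
\Sigma_s=\zeta|\cdot|^s\boxtimes\tau_s\boxtimes\zeta^\theta|\cdot|^s\boxtimes\zeta\boxtimes\pi.
\]
Here and below, the two twisted copies of $\zeta$ are omitted if $\tau^+=\tau$, and the untwisted copy is omitted if $\pi^+=\pi$. Let $v$ be the Weyl element with
\[
v\Sigma_s=\zeta|\cdot|^s\boxtimes\zeta\boxtimes\zeta|\cdot|^{-s}\boxtimes\tau_s\boxtimes\pi.
\]
Put $\Xi_s=\zeta|\cdot|^s\times\zeta\times\zeta|\cdot|^{-s}$, and let $P'$ be the standard parabolic subgroup whose Levi component carries $\Xi_s\boxtimes(\tau_s\rtimes\pi)$. The intertwining integral $J(v)$ and Frobenius reciprocity give a meromorphic family of equivariant maps
\[
\beta(s)\colon\Jac_{P'}(\tau^+_s\rtimes\pi^+)\to\Xi_s\boxtimes(\tau_s\rtimes\pi).
\]

We first show that $\beta$ is holomorphic at $0$ and that $\beta(0)$ is surjective, by the method of \cite[IV.1]{Wa}. The geometric lemma \cite[Theorem 5.2]{BZ} gives a filtration of the source over $\C[q_E^{\pm s}]$. Refine it by decomposing the Jacquet modules of $\tau^+$ and $\pi^+$ according to the cuspidal supports of their general linear factors. By (J1), (J2) and the $Z$-reducedness assumptions, exactly one graded piece has the general linear support of $\Xi_0$ at $s=0$. This piece is $\Xi_s\boxtimes(\tau_s\rtimes\pi)$. On the corresponding step of the filtration, the integral defining $\beta(s)$ has compact support and is the projection onto that piece.

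We can separate this support from the others by the Bernstein centre of the general linear factor. This gives an element of the centre, with coefficients in $\C[q_E^{\pm s}]$, which maps the whole source into that step and acts on $\Xi_s$ by a scalar $h(s)$ with $h(0)\ne0$. So $h(s)\beta(s)$ is holomorphic, and both claims follow.

Let $w^+$ be the Weyl element defining $J(s;\tau^+,\pi^+)$. It takes $\Sigma_s$ to $\Sigma_{-s}$. The embedding $\tau^+\hookrightarrow\zeta\times\tau\times\zeta^\theta$ is unique up to a scalar by (J1). So $J(s;\tau^+,\pi^+)$ is the restriction of $J(w^+)$, up to a constant independent of $\pi$. The element $w'=vw^+v^{-1}$ exchanges the two twisted copies of $\zeta$ and changes the sign of the factor $\tau_s$. The product formula for intertwining integrals gives
\[
J(v)J(w^+)=c(s)J(w')J(v).
\]

Here $c(s)$ is a quotient of products of rank one scalars $J_{Q|Q'}J_{Q'|Q}$, times the value of the inducing data on an element of the split centre, which accounts for the representatives. Every root inverted by $v$, $w^+$ or $w'$ pairs non-trivially with the direction of $s$. So all these operators are defined for generic $s$, and $c$ is a nonzero meromorphic function. The rank one scalars may be computed on standard modules. By (T2), they are products of $\gamma$-factors. Hence $c$ depends on $\pi$ only through its infinitesimal parameter.

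Finally, $J(w')$ is induced from $U(s)\boxtimes J(s;\tau,\pi)$, where $U(s)\colon\Xi_s\to\Xi_{-s}$ does not depend on $\pi$. Absorbing constants into $c$, we obtain
\[
\beta(-s)\circ\Jac_{P'}J(s;\tau^+,\pi^+)=c(s)\bigl(U(s)\boxtimes J(s;\tau,\pi)\bigr)\circ\beta(s).
\]
Since $\beta(0)$ is surjective, the leading term of $c(s)U(s)\boxtimes J(s;\tau,\pi)$ is $j(\tau^+,\pi^+)\cdot\mathrm{id}$. Both assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\emph{Step 1: good parity.} Let $\psi=\psi_\good$, and order the summands so that $B_1\le\dots\le B_m$. Raise the last block $N_m$ times, then the previous one $N_{m-1}$ times, and so on, with $N_m\gg\dots\gg N_1\gg0$. Every step is admissible, and the result is separated. We descend along this chain. Propositions \ref{packet} and \ref{descent} give (1).

We claim that every $\pi\in\Pi_\psi$ is $\pi_{\psi_j}$-scalar for all $j$, and that
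\begin{equation}\label{key}
e(\pi_{\psi_j},\pi)=(-1)^{n(\phi_{\psi_j},\phi_\psi)}\pair{e_j,\pi}_\psi.
\end{equation}
This holds for separated parameters by Propositions \ref{packet} and \ref{irred}. Suppose that it holds for $\psi^+$, and apply Proposition \ref{operators} with $\tau^+=\pi_{\psi^+_j}$ and $\tau=\pi_{\psi_j}$. It shows that $\pi$ is $\pi_{\psi_j}$-scalar. All members of a packet have the same infinitesimal parameter by (C1). So (E) and Proposition \ref{descent} show that $e(\pi_{\psi_j},\pi)\pair{e_j,\pi}_\psi$ is constant on $\Pi_\psi$. By (P1), a representation $\pi_*$ with parameter $\phi_\psi$ belongs to $\Pi_\psi$, and $\pair{e_j,\pi_*}_\psi=\eta_{\pi_*}(\phi_{\psi_j})$. Evaluating the constant at $\pi_*$ proves \eqref{key}, which is (2).

\emph{Step 2: the other parity.} Let $\psi$ be as in Step 1, and let $\tau=\pi_{\psi'}$ with $\psi'$ irreducible, self-dual and not of good parity. Every supercuspidal $\sigma$ is $\tau$-scalar. Indeed, this holds by Proposition \ref{irred} (2) after the block of $\psi'$ has been raised far enough, and it descends by Proposition \ref{operators} with $\pi^+=\pi=\sigma$. The general linear part of the cuspidal support of $\pi\in\Pi_\psi$ lies on good lines. So $\pi$ is $\tau$-scalar by Lemma \ref{commute}. Also $e(\tau,\pi)=1$ and $n(\phi_\tau,\phi_\psi)=0$. Thus \eqref{key} holds for $\psi'$ too, with the character value taken to be $1$.

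\emph{Step 3: arbitrary parameters.} Let $\Pi_\psi$ be the multi-set of constituents of the $\pi_{\psi_\bad}\rtimes\pi'$ with $\pi'\in\Pi_{\psi_\good}$, each carrying the character of $\pi'$. Then \eqref{ECR} holds by the definition of $\Theta$.

Let $\tau$ be as in Step 1 or Step 2. The product $\tau\times\pi_{\psi_\bad}$ is irreducible by unitarity. By Lemma \ref{commute} and (E), all constituents of $\pi_{\psi_\bad}\rtimes\pi'$ are $\tau$-scalar with the same value of $e$. On a Langlands constituent, this value is
\[
(-1)^{n(\phi_\tau,\phi_\psi)-n(\phi_\tau,\phi_{\psi_\good})}e(\tau,\pi').
\]
So \eqref{key} holds for $\psi$, in both parities. This proves (1) and (2).

By (2), isomorphic summands have equal character values. For linear $G$, the characters are also trivial on $\sum_ie_i$, because $[\phi_+,\phi_-]=[\phi_-,\phi_+]$. They are therefore characters of the usual component group.

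\emph{Step 4: the intertwining relation.} The first assertion of (3) now follows from (P2) and \eqref{ECR}. We check that $R(s;\tau_i,\pi_0)$ is holomorphic at $0$. If $\psi'_i$ is not of good parity, then $\pi_0$ is $\tau_i$-scalar and Lemma \ref{value} applies. Otherwise, $\pi_0$ is a constituent of $\pi_{\psi_{0,\bad}}\rtimes\pi'$ for some $\pi'\in\Pi_{\psi_{0,\good}}$. By (P2) and (1), $\tau_i\rtimes\pi'$ is multiplicity-free. By Theorem \ref{main1}, the leading coefficient of $J(s;\tau_i,\pi')$ is invertible. By Lemma \ref{commute} and functoriality, so is that of $J(s;\tau_i,\pi_0)$. Lemma \ref{diagram} (2) then gives the holomorphy.

The $\tau_i$ are unitary, so Theorem \ref{main1} (2) applies. The quotient of $R_P(w,\lambda;\psi_M)$ by $R_P(w,\lambda)$ is
\[
\prod_{i\in I_w}\frac{\gamma_A(\lambda_i,\phi_{\tau_i}\otimes\phi_{\psi_0}^\vee)}{\gamma_A(\lambda_i,\phi_{\tau_i}\otimes\phi_{\pi_0}^\vee)},
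\]
which is holomorphic at $0$ by \eqref{gamma}. Multiplying its value by \eqref{formula}, we find that $R_P(w,0;\psi_M)$ acts on a constituent $\pi$ of $I_P(\pi_M)$ by
\[
(-1)^{n(\phi_w,\phi_\psi)-n(\phi_w,\phi_\pi)}\eta_\pi(\phi_w)=\prod_{i\in I_w}(-1)^{n(\phi_{\tau_i},\phi_\psi)}e(\tau_i,\pi).
\]
By \eqref{key}, this is $\pair{s_w,\pi}_\psi$, which proves \eqref{LIR}. \qed

\begin{thebibliography}{AGIKMS}
\bibitem[Ar]{Ar} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.
\bibitem[At1]{At1} H. Atobe, \emph{Construction of local $A$-packets}, J. reine angew. Math. 790 (2022).
\bibitem[At2]{At2} H. Atobe, \emph{An analogue of ladder representations for classical groups}, Int. Math. Res. Not. (2024).
\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.
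\bibitem[AKMS]{AKMS} H. Atobe, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{The local intertwining relation for inner forms of $\GL_N$}, arXiv:2611.31683.
\bibitem[BJ]{BJ} D. Ban and C. Jantzen, \emph{The Langlands quotient theorem for finite central extensions of $p$-adic groups}, Glas. Mat. 48 (2013).
\bibitem[Ba]{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).
\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, 1984.
\bibitem[BZ]{BZ} J. Bernstein and A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).
\bibitem[BW]{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
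\bibitem[CF]{CF} F. Chen, \emph{Commutation of transfer and Aubert--Zelevinski involution for metaplectic groups}, arXiv:2410.02481.
\bibitem[CJ]{CJ} J. Chen, \emph{Construction of local Arthur packets for metaplectic groups and the Adams conjecture}, arXiv:2603.11602.
\bibitem[GS]{GS} W. T. Gan and G. Savin, \emph{Representations of metaplectic groups I: epsilon dichotomy and local Langlands correspondence}, Compos. Math. 148 (2012).
\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HM]{HM} M. Hanzer and G. Mui\'c, \emph{Parabolic induction and Jacquet functors for metaplectic groups}, J. Algebra 323 (2010).
\bibitem[Is1]{Is1} H. Ishimoto, \emph{Local intertwining relation for metaplectic groups}, Compos. Math. 156 (2020).
\bibitem[Is2]{Is2} H. Ishimoto, \emph{The endoscopic classification of representations of non-quasi-split odd special orthogonal groups for generic parameters}, Int. Math. Res. Not. (2024).
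\bibitem[KKKO]{KKKO} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. 151 (2015).
\bibitem[KL]{KL} A. Kret and E. Lapid, \emph{Jacquet modules of ladder representations}, C. R. Math. Acad. Sci. Paris 350 (2012).
\bibitem[LM]{LM} E. Lapid and A. M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. 339 (2018).
\bibitem[Le]{Le} B. Leclerc, \emph{Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups 8 (2003).
\bibitem[Li]{Li} W.-W. Li, \emph{Arthur packets for metaplectic groups}, arXiv:2410.13606.
\bibitem[Luo]{Luo} C. Luo, \emph{Endoscopic character identities for metaplectic groups}, J. reine angew. Math. 768 (2020).
\bibitem[M{\oe}]{Moe} C. M{\oe}glin, \emph{Multiplicit\'e $1$ dans les paquets d'Arthur aux places $p$-adiques}, Clay Math. Proc. 13, 2011.
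\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).
\bibitem[Ta]{Ta} M. Tadi\'c, \emph{On characters of irreducible unitary representations of general linear groups}, Abh. Math. Sem. Univ. Hamburg 65 (1995).
\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\bibitem[X1]{X1} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$}, Manuscripta Math. 154 (2017).
\bibitem[X2]{X2} B. Xu, \emph{On M{\oe}glin's parametrization of Arthur packets for $p$-adic quasisplit $\Sp(N)$ and $\SO(N)$}, Canad. J. Math. 69 (2017).
\bibitem[Z]{Z} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).
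\end{thebibliography}

\end{document}
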